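\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title{On the classification of extremal quasiconvex quadratic forms and of their acoustic determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the extremal quasiconvex quadratic forms on $3\times3$ matrices, and we determine all quasiconvex forms whose acoustic tensor has a prescribed smooth, or extremal and non-square, determinant. There are at most $496$ such forms up to equivalence, and for an open set of positive sextics there are none.
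\end{abstract}

\section{Introduction}
\label{sec:intro}

A homogeneous linearly elastic body clamped along its boundary can be stable only if its energy $f(\xi)$, a quadratic form on $3\times3$ matrices, satisfies the Legendre-Hadamard condition
$$f(x\otimes y)=x^TT(y)x\geq0\qquad\text{for all}\quad x,y\in\R^3.$$
The symmetric matrix $T(y)$, whose entries are quadratic forms in $y$, is the acoustic tensor of $f$. For quadratic forms the condition is equivalent to quasiconvexity \cite{Dac}. The tensor $T$ determines $f$ up to a null-Lagrangian, and we identify forms with the same $T$. The determinant $P(y)=\det T(y)$ is a non-negative ternary sextic. A sextic that arises in this way from a quasiconvex form will be called an \emph{acoustic determinant}.

In this paper we recover $f$ from $P$, and use this to describe all the extremal forms.

The form $f$ is polyconvex exactly when $f(x\otimes y)$ is a sum of squares of bilinear forms. Terpstra \cite{Ter} showed that every quasiconvex form is polyconvex if one of the two dimensions is $2$, and that this fails for $3\times3$ matrices. The forms that are furthest from being polyconvex were singled out by Milton \cite{Mil}.

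\begin{Definition}
A non-zero quasiconvex form $f$ is extremal if no non-zero bilinear form $l$ satisfies $l(x,y)^2\leq f(x\otimes y)$ for all $x,y$. A non-negative polynomial is extremal if it spans an extreme ray of the cone of non-negative forms of its degree.
\end{Definition}

Harutyunyan and Milton \cite{HM1} posed the problem of characterizing all extremals, and proved that an orthotropic form is extremal if $P$ is extremal and not a square. They removed the symmetry assumption in \cite{HM2}, and Harutyunyan and Hovsepyan \cite{HH} showed that such a form is even an extreme ray. Blekherman, Rai\c t\u a, Shankar and Sinn \cite{BRSS} proved that every extremal is an extreme ray. Using examples of Buckley and \v Sivic \cite{BS}, they also showed that the determinant of an extremal need not be extremal. Harutyunyan and Amirkhanyan \cite{HA} recently found a family of trigonal extremals and proved that there are no orthotropic ones. These results recognize extremals or exhibit particular families, but do not say which extremals exist. Behind this lies the question of Quarez \cite[Section 7]{Qua}, repeated in \cite{BS,HH}, of which sextics are acoustic determinants. Br\"user and Kummer \cite{BK} showed that the Robinson polynomial is not one, whereas every smooth positive quartic has the analogous $2\times2$ representation.

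We answer both questions by means of the periods of the K3 surface $w^2=P(y)$. We prove the following.
\begin{itemize}
\item Up to linear changes of $x$ and $y$, an extremal is determined by its acoustic determinant. The extremals are parametrized by a number $t\in[0,1/2)$ and a point of nine-dimensional hyperbolic space outside an explicit family of disjoint hyperplanes, modulo an explicit arithmetic group (Theorem~\ref{th:class}).
\item An extremal sextic that is not a square is the determinant of an extremal form, unless it equals $b^2+ac$ with $a$ a positive definite quadratic form. In that case it is not an acoustic determinant at all (Theorem~\ref{th:poly}).
\item The quasiconvex forms with a given smooth determinant correspond to those of $496$ explicit classes that satisfy certain linear conditions on the periods (Theorem~\ref{th:main}). In particular the acoustic determinants are not dense among the non-negative sextics (Corollary~\ref{cor:ineq}).
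\end{itemize}
Theorem~\ref{th:main} also covers sextics whose singular points are real double points. We do not treat the inverse problem for other singular sextics, and they do not occur as determinants of extremals.

The passage from symmetric matrices to line bundles of order two is classical \cite{Bea}, and it is also the starting point of \cite{BK}. The period theory of real sextics is due to Nikulin \cite{Nik}, see also \cite{DI}. K3 surfaces were brought into the study of non-negative sextics in \cite{BHORS}. The role of nine and ten real zeros was found in \cite{KS,BRSS}, and the $496$ classes go back to Coble \cite{Cob}.

\section{Motivations for studying extremals and their determinants}
\label{sec:motivation}

In the translation method one bounds the effective tensor of a composite by subtracting a quasiconvex form from the energy of each phase. Every quasiconvex form is the sum of a polyconvex form and, possibly, one extremal, and the polyconvex part can be discarded without weakening the bound \cite{Mil}. A list of the extremals is therefore a list of the translations, other than null-Lagrangians, that ever need to be tried for gradient fields in three dimensions. It also describes the whole cone of quasiconvex forms.

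The determinant $P(y)$ is, at unit density, the product of the squared speeds of the three plane waves travelling in the direction $y$. It is unchanged when $T$ is replaced by $A^TTA$ with $A\in SL_3(\R)$. The space of acoustic tensors has dimension $36$, this group has dimension $8$, and the space of sextics has dimension $28$. So one expects finitely many tensors with a given determinant, and the difficulty is to decide which of them are positive semi-definite.

\section{Periods of non-negative sextics}
\label{sec:periods}

We first introduce the lattices in which the periods lie. Let $I$ have an orthogonal basis $e_0,\dots,e_{10}$ with $e_0^2=1$ and $e_i^2=-1$ for $i\geq1$. We write
$$(d;m_1,\dots,m_{10})=de_0-\sum m_ie_i$$
and call $d$ the degree. Repeated entries are abbreviated by exponents and final zeros are omitted. The vector $k=(3;1^{10})$ has $k^2=-1$ and is characteristic, i.e., $k\cdot\alpha\equiv\alpha^2\pmod2$. The lattice $E=k^\perp$ is even and unimodular of signature $(1,9)$, and $I=\Z k\oplus E$.

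A \emph{root} is a vector of square $-2$. Let $W$ be the group generated by the reflections in the roots of $E$. Let $H$ be the cone of vectors $q\in E\otimes\R$ with $q^2>0$ and positive degree. Let $\Delta$ be the set of real vectors $p=(p_0;p_1,\dots,p_{10})$ with
$$p^2>0,\qquad k\cdot p>0,\qquad p_1\geq\dots\geq p_{10}\geq0,\qquad p_0\geq p_1+p_2+p_3,$$
and put $\cN=W\Delta$. The following is known \cite{Vin,CD}.

\begin{itemize}
\item[(L1)] $W$ consists of all isometries of $E$ that preserve $H$. It is transitive on the roots of $E$ and induces every isometry of the quadratic space $E/2E$. Its simple roots are $e_0-e_1-e_2-e_3$ and $e_i-e_{i+1}$, and every root of $E$ of positive degree is non-negative on $\Delta$. The classes in $E/2E$ of square $2$ modulo $4$ are the classes of roots. There are $496$ of them, and we call them \emph{root classes}.
\item[(L2)] The isometries of $I$ that preserve the positive cone form a reflection group, whose simple roots are those of $W$ together with $e_{10}$ and $k$. The set $\cN$ is one of the convex chambers cut out by the hyperplanes $\ve^\perp$ with $\ve^2=-1$, with its face $k\cdot p=0$ removed. Its stabilizer is $W$, with fundamental domain $\Delta$. A vector of square $-1$ orthogonal to a point of $\cN$ lies in $\pm We_{10}$.
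\end{itemize}
We denote by $\eta_0$ the class of the root $(4;3,1^9)$, so that $\eta_0\equiv e_1+\dots+e_{10}$ modulo $2I$. Next put
$$L=\{(\alpha,\beta)\in I\times E:\ \alpha\equiv\beta \bmod 2I\},\qquad(\alpha,\beta)^2=\tfrac12(\alpha^2+\beta^2).$$
This is the even lattice $\langle-2\rangle\oplus U^2\oplus E_8(-1)^2$, where $U$ is the hyperbolic plane. It carries the involution $\iota(\alpha,\beta)=(\alpha,-\beta)$, and the group
$$\Gamma=\{(g,g')\in W\times W:\ g\equiv g'\bmod 2\}$$
acts on it. The radical of $L/2L$ is spanned by $\kappa=(2k,0)$. We put $V=L/(2L+\Z\kappa)$ and embed $E/2E$ in $V$ by $\eta\mapsto(2\eta,0)\equiv(0,2\eta)$.

\begin{Definition}
A complex sextic $P$ is simple if the plane curve $C=\{P=0\}$ has only $ADE$ singularities. A non-negative sextic is tame if all singular points of the complex curve $C$ are isolated real double points.
\end{Definition}

Smooth positive sextics are tame, and tame sextics are simple. For a simple $P$, the minimal resolution $X$ of the double plane $w^2=P(y)$ is a K3 surface. Let $h\in H^2(X,\Z)$ be the pull-back of the class of a line. We use the following standard facts, see \cite{Sha,Deg} for the first two, \cite{Nik} for the third and \cite{vG} for the setting of the fourth.

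\begin{itemize}
\item[(K1)] A marking is an isometry $h^\perp\to L$, taken modulo the finite group generated by the reflections in the exceptional curves. The marked simple sextics form a complex manifold $\cM$. Locally, the map from $\cM$ to the space of sextics is the quotient by this finite group.
\item[(K2)] The class of the holomorphic $2$-form defines the period map from $\cM$ to $\{\omega\in\mathbb P(L\otimes\C):\omega^2=0,\ \omega\cdot\bar\omega>0\}$. It is a submersion, and its image is the complement of the hyperplanes orthogonal to the roots that vanish in $V$. Its fibres are the $GL_3(\C)$-orbits, and the stabilizers consist of the scalar cube roots of unity. A vector of $L$ is algebraic if and only if it is orthogonal to the period. The algebraic roots form the sum of the root systems of the singular points of $C$.
\item[(K3)] A smooth real sextic is positive if and only if $(y,w)\mapsto(\bar y,\bar w)$ acts as $\iota$ for some marking. Indeed, for a positive sextic the two real structures $w\mapsto\pm\bar w$ have as real loci a sphere and the empty set. By Nikulin's classification their invariant lattices are $I(2)$ and $E(2)$, and the latter occurs only for the empty locus. The gluing of the two lattices is unique by (L1).
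\item[(K4)] For smooth $C$, the group $H^1(C,\Z/2)=H_1(C,\Z/2)$ of line bundles $\eta$ with $\eta^2\cong\cO_C$ is isomorphic to $V$. Here a cycle on $C$ is sent to the preimage in $X$ of a $2$-chain that it bounds in the plane. The isomorphism commutes with deformation and conjugation and sends vanishing cycles to vanishing roots. For singular simple $C$, such a line bundle extends uniquely to nearby curves, and so has a class in $V$. The classes obtained are those orthogonal modulo $2$ to all algebraic roots.
\end{itemize}
We use the same letter for a line bundle and its class.

\begin{Lemma}
\label{lem:periods}
Every non-negative simple sextic has a period $(p,0)+i(0,q)$ with $(p,q)\in\cN\times H$. The pair $(p,q)$ is well defined up to $\Gamma$ and positive scaling of each entry. This gives a bijection from the non-negative simple sextics modulo $GL_3(\R)$ to such pairs modulo $\Gamma$ and scaling.
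\end{Lemma}

\begin{proof}
Conjugating the coefficients and composing the marking with $\iota$ defines an antiholomorphic involution of $\cM$. Let $\cM^+$ be the set of its fixed points whose period has the stated form, with $p^2=q^2$. It is closed in $\cM$, because $\kappa$ is never algebraic.

Every such period lies in the image of the period map. Indeed, a root that vanishes in $V$ is $(2\alpha,2\beta)$ with $\alpha+\beta\equiv k$ modulo $2I$ and $\alpha^2+\beta^2=-1$. If it is orthogonal to the period, then $\beta=0$, and $\alpha$ is a characteristic vector of square $-1$ orthogonal to $p$. This contradicts (L2). By (K2) and Hilbert's Theorem 90, the fixed points in each such fibre form exactly one $GL_3(\R)$-orbit, and the period map is open on $\cM^+$. The smooth sextics are dense in $\cM^+$ and are positive by (K3), so all sextics in $\cM^+$ are non-negative.

Conversely, by (K3), (L1) and (L2), a smooth positive sextic has a marking in $\cM^+$, unique up to $\pm\Gamma$. Let $P$ be non-negative and simple. The positive sextics in a small ball around $P$ form a convex set that accumulates at $P$. The singular ones among them have two conjugate singular points, so they have codimension two, and the smooth ones form a connected set. By (K1), $P$ also has a marking in $\cM^+$, unique up to $\pm\Gamma$.
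\end{proof}

We call $(p,q)$ the \emph{periods} of $P$. An isolated real zero of $P$ of multiplicity two has the local form $u^2+z^{2n}$, with two conjugate branches. If all real zeros are of this kind, we let $\delta(P)$ be the sum of the numbers $n$. This applies to every non-negative simple sextic.

\begin{Lemma}
\label{lem:zeros}
Let $P$ be a non-negative simple sextic with periods $(p,q)$.
\begin{itemize}
\item[(a)] $\delta(P)$ is the number of pairs $\pm\ve\in I$ with $\ve^2=-1$ and $\ve\cdot p=0$. A zero $u^2+z^{2n}$ accounts for $n$ of them, $\ve_1,\dots,\ve_n$. The line bundle obtained from $\cO_C$ by regluing its two branches with the sign $-1$ has class $\sum(2\ve_i,0)$.
\item[(b)] If $P$ is tame, each algebraic root is $(2\ve,0)$ or $(\ve+\ve',\beta)$, with $\ve,\ve'$ as in (a).
\item[(c)] If $\delta(P)\geq9$ and $p\in\Delta$, then $p$ is proportional to $(1;t)$ with $0\leq t<1$, or to $(1+t;1,t)$ with $0<t\leq1$. We have $\delta(P)=10$ exactly for $p$ proportional to $e_0$.
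\end{itemize}
\end{Lemma}

\begin{proof}
The $\iota$-invariant algebraic roots are the vectors $(2\ve,0)$ with $\ve$ as in (a). Non-real singular points are exchanged by conjugation and carry none of them. Near a real zero, a nearby smooth positive sextic has the local form $u^2+\prod_{i=1}^n(z-z_i)(z-\bar z_i)$. The vanishing roots form the system $A_{2n-1}$ of differences of the $2n$ symbols $z_i,\bar z_i$. Conjugation acts on it as plus or minus the permutation $z_i\leftrightarrow\bar z_i$. The sign is minus, since the anti-invariant part $E(2)$ of $L$ has no roots. So the invariant roots are the $n$ pairs $\pm(z_i-\bar z_i)$. Their vanishing cycles add up to a boundary circle of the Milnor fibre, which is dual to the reglued bundle. This proves (a).

Any other root $(\alpha,\beta)$ of $A_{2n-1}$ has $\alpha^2=\beta^2=-2$ and has product $\pm1$ with exactly two of the $(2\ve_i,0)$. This proves (b).

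In (c), the simple roots orthogonal to $p$ have a component of type $B_{\delta(P)}$ that contains $e_{10}$. It must contain $e_9-e_{10},\dots,e_3-e_4$ and one of $e_2-e_3$ and $e_0-e_1-e_2-e_3$. These are the two stated cases.
\end{proof}

\begin{Lemma}
\label{lem:irred}
Assume that the real zeros of a non-negative sextic $P$ are isolated double points and that $\delta(P)\geq9$. Then either $P$ is irreducible over $\C$ and tame, with normalization of genus $10-\delta(P)$, or $\delta(P)=9$ and $P=g\bar g$, where the cubics $g$ and $\bar g$ meet only in real points.
\end{Lemma}

\begin{proof}
If $P$ is reducible over $\R$, it is the product of a quadratic and a quartic without a common real zero, and $\delta(P)\leq1+6$. If $P=g\bar g$ is irreducible over $\R$, a zero $u^2+z^{2n}$ is an intersection point of $g$ and $\bar g$ of multiplicity $n$, and B\'ezout's theorem applies. If $P$ is irreducible over $\C$, we use the genus formula and the fact that non-real singular points come in pairs.
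\end{proof}

\section{Symmetric determinantal representations and relations to the periods}
\label{sec:representations}

Let $T$ be a symmetric $3\times3$ matrix of quadratic forms whose determinant $P$ is simple, and assume that $T$ has rank two at every point of $C$. The cokernel $F$ in
\begin{equation}
\label{eq:res}
0\to\cO(-2)^3\stackrel{T}{\longrightarrow}\cO^3\to F\to0
\end{equation}
is a line bundle on $C$. The cofactor matrix gives an isomorphism $F^2\cong\cO_C(4)$, under which the squares of the three generating sections are the principal $2\times2$ minors. Thus $F=\eta(2)$ with $\eta^2\cong\cO_C$. By (\ref{eq:res}) we have $H^0(\eta(1))=0$, so $\eta$ is non-trivial. We say that $T$ \emph{represents} $\eta$.

The rank condition holds whenever $T$ is positive semi-definite and $P$ is tame. Indeed, $C$ is smooth at its non-real points. If $T$ had rank at most one at a real point, a positive semi-definite Schur complement of size at least two would vanish there, and $P$ would vanish to order at least four.

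\begin{Lemma}
\label{lem:sign}
Let $P$ be tame with $\delta(P)=10$ and $p=e_0$. Let $\eta$ be non-trivial with $\eta^2\cong\cO_C$. Assume that some $\eta(j)$ has a section $s$ whose square is a real form that is positive at the singular points. Then $\eta$ is glued with the sign $-1$ at every singular point, and its class is $\eta_0$.
\end{Lemma}

\begin{proof}
The normalization of $C$ is rational, so $\eta$ is trivial on it and is determined by its gluing signs. Regard $s$ as a section of $\cO(j)$ on the normalization. Since $s^2$ is real, the conjugate section is $\pm s$. The values of $s$ on the two branches at a singular point are real and non-zero, and conjugation exchanges the branches. So the two values differ by the same sign at every singular point. This sign is $-1$ because $\eta$ is non-trivial. The class is given by Lemma~\ref{lem:zeros}(a).
\end{proof}

\textbf{Example 1.} The quasiconvex form of Choi and Lam \cite{CL},
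$$\xi_{11}^2+\xi_{22}^2+\xi_{33}^2-2(\xi_{11}\xi_{22}+\xi_{22}\xi_{33}+\xi_{33}\xi_{11})+\xi_{12}^2+\xi_{23}^2+\xi_{31}^2,$$
has an acoustic tensor $T_*$ with determinant $y_1^4y_2^2+y_2^4y_3^2+y_3^4y_1^2-3y_1^2y_2^2y_3^2$. The zeros of this sextic are the four points $(1,\pm1,\pm1)$, with $n=1$, and the three coordinate points, with $n=2$. So it is tame, $\delta=10$, and we may take $p=e_0$. After a linear change of $x$, a principal minor of $T_*$ is positive at all these zeros. By Lemma~\ref{lem:sign}, $T_*$ represents $\eta_0$.\\

We next decide which line bundles are represented over $\C$.

\begin{Definition}
An obstruction for a non-zero class $\eta\in V$ on a marked simple sextic is an algebraic vector $v\in L$ with class $\eta$ and $v^2\in\{-2,-4,-6\}$.
\end{Definition}

\begin{Theorem}
\label{th:complex}
Let $P$ be a simple sextic and $\eta$ a non-trivial line bundle with $\eta^2\cong\cO_C$. Then $\eta$ is represented by some $T$ if and only if it has no obstruction. The matrix $T$ is unique up to $T\mapsto\lambda A^TTA$, and it can locally be chosen to depend continuously on $(P,\eta)$. If $P$ is real and $\eta$ is invariant under conjugation, then $T$ can be chosen real, and it is unique up to real $\lambda$ and $A$.
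\end{Theorem}

\begin{proof}
Put $F=\eta(2)$. Fix the class $\eta$, and let $\cM_\eta\subset\cM$ be the open set on which it is the class of a line bundle. Let $\Theta\subset\cM_\eta$ be the set on which the multiplication map
$$\mu\colon H^0(F)\otimes H^0(\cO(1))\to H^0(F(1))$$
is not injective. The kernel of $\mu$ is $H^0(F\otimes\Omega^1_{\mathbb P^2}(1))$, and this sheaf has Euler characteristic $3\cdot3-9=0$. So $\Theta$ is locally the zero set of one holomorphic function.

\medskip
\textbf{Step 1: $\eta$ is represented exactly outside $\Theta$.} If (\ref{eq:res}) holds, then $\mu$ is bijective. Conversely, let $\mu$ be injective. Then $H^0(F(-1))=0$, because a section would give a Koszul relation. By Serre duality $H^1(F)=0$. Hence $F$ is $1$-regular, $h^0(F)=3$, $h^0(F(1))=9$, and $\mu$ is bijective. The graded module of $F$ thus has three generators of degree $0$ and no relation of degree $1$. So $F$ is the cokernel of a $3\times3$ matrix $M$ of quadratic forms.

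The cokernel of $M^T$ is $F^{-1}(4)\cong F$. After multiplying $M$ on the left by a constant matrix we may therefore assume that $M^T=MB$, with $B$ constant. Then $M=B^TMB$, so $B^T$ induces an automorphism of $F$ and is a scalar. Thus $M^T=\pm M$, and the minus sign is impossible because $\det M\neq0$.

If $T$ and $T'=ATB$ are both symmetric, the same argument shows that $A$ is a multiple of $B^T$. The construction can be done in families. If $\eta$ is invariant under conjugation, then $F$ is defined over $\R$, because $h^0(F)$ is odd, and the construction can be done over $\R$.

\medskip
\textbf{Step 2: The components of $\Theta$.} They have codimension at most one, so a general point of each is a curve with at most one node. Such a curve is irreducible. By \cite[Theorem B]{Bea}, $F$ then has a minimal resolution by a symmetric matrix $\bigoplus\cO(-2-a_i)\to\bigoplus\cO(a_i)$, with $\sum(a_i+1)=3$. The entries have degrees $a_i+a_j+2$ and vanish when this number is not positive. Since $H^0(\eta)=0$ we have $a_i\leq1$, and hence $a_i\geq-2$.

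Let $n_j$ be the number of $a_i$ equal to $j$. Rows with $a_i=-2$ are supported in the columns with $a_j=1$, and rows with $a_i<0$ in the columns with $a_j\geq0$. As the determinant is irreducible, we get $n_{-2}<n_1$ unless $n_{-2}=0$, and $n_{-1}+n_{-2}<n_0+n_1$. Besides $(0,0,0)$, this leaves the types
$$(1,0),\quad(0,0,0,-1),\quad(1,1,-2),\quad(1,0,-1),\quad(0,0,0,-1,-1),$$
which are also listed in \cite{BK}. In the last two types $P$ lies in the square of the ideal of a scheme of length at least two. These cannot occur on a curve with at most one node. We consider the other three.

\textbf{Case N: $(1,1,-2)$.} The last row is $(l_1,l_2,0)$, and $C$ has its node at $l_1=l_2=0$. The upper $2\times2$ block is invertible there, so the generators $s_1,s_2\in H^0(\eta(1))$ vanish at the node. Then $s_1/l_2=-s_2/l_1$ is a section of $\eta$ on the normalization. So $\eta$ is glued by $-1$ at the node, and it is the class of the vanishing root $v$.

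\textbf{Case A: $(1,0)$.} Here $P=ac-b^2$ with $a,b,c$ of degrees $2,3,4$. For general $a,b,c$, the curve $D=\{a=0,\ w=ib\}$ is smooth and rational with $D\cdot h=2$. So $v=D-h\in L$ is algebraic and $v^2=-4$.

\textbf{Case B: $(0,0,0,-1)$.} The matrix consists of a $3\times3$ block $S(y)$ bordered by a linear vector $l(y)$. In the general case, $X$ is the surface $x\cdot l(y)=x^TS(y)x=0$ in $\mathbb P^2\times\mathbb P^2$. The class $h'$ of a line in the $x$-plane has $h'^2=2$ and $h\cdot h'=4$. So $v=h'-2h\in L$ is algebraic and $v^2=-6$.

The matrices of type A form an irreducible family. Its general member has a smooth determinant, by Bertini's theorem, and carries an algebraic vector in $L$. So these determinants lie in an irreducible proper subvariety of the space of sextics, and the singular ones among them have codimension at least two. The same holds for type B. It follows that every component of $\Theta$ is a divisor, along which a vector $v$ from one of the three cases is algebraic.

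\medskip
\textbf{Step 3: In Cases A and B the class of $v$ is $\eta$.} By irreducibility it suffices to check this on one component of each type. For $j=2,3$, take orthogonal roots $\lambda_1,\dots,\lambda_j$ in a summand $E_8(-1)$ of $L$, and a very general marked sextic on which they are algebraic. It has $j$ nodes, and its algebraic vectors are the integral combinations of the $\lambda_i$. Let $\eta=\sum\lambda_i$, which is the bundle glued by $-1$ at each node.

Forms that vanish at the nodes give sections of the twists of $\eta$. For $j=2$ we get a section of $\eta(1)$. For $j=3$ we get three independent sections of $\eta(2)$ with a common zero. Both are incompatible with (\ref{eq:res}), so our point lies on a component of $\Theta$. The vector $v$ of that component is a combination of the $\lambda_i$.

For $j=2$, no combination has square $-6$, and no root $\pm\lambda_i$ has class $\eta$. So we are in Case A and $v=\pm\lambda_1\pm\lambda_2\equiv\eta$. This settles Case A. For $j=3$, no combination of square $-2$ or $-4$ has class $\eta$. So we are in Case B and $v=\pm\lambda_1\pm\lambda_2\pm\lambda_3\equiv\eta$. Hence there is an obstruction at every point of $\Theta$.

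\medskip
\textbf{Step 4: Every obstruction forces the point to lie in $\Theta$.} For each of the squares $-2,-4,-6$, there are a vector $v$ and an open piece of the locus $v\cdot\omega=0$ that lies in $\Theta$ for $\eta\equiv v$. For $-4$ and $-6$ this was shown in Step 3. For $-2$, the lines through the node give sections of $\eta(1)$.

On each component of the locus $v\cdot\omega=0$, the smooth sextics, or the one-nodal ones if $v^2=-2$, form a connected dense subset of $\cM_\eta$. As $\Theta$ is closed and analytic, it contains the part of that component that lies in $\cM_\eta$. Finally, the vectors of a given square with non-zero class in $V$ are primitive and have divisibility one. By Eichler's criterion \cite{GHS}, the isometry group of $L$ permutes the components of the corresponding loci transitively. This completes the proof.
\end{proof}

\section{Quasiconvex quadratic forms with a prescribed determinant}
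\label{sec:main}

We can now state the result on which the rest of the paper depends.

\begin{Theorem}
\label{th:main}
Let $P$ be a tame sextic with periods $(p,q)$. Call a root $r\in E$ critical if
$$|r\cdot p|\leq k\cdot p\qquad\text{or}\qquad r\cdot q=0.$$
The quasiconvex forms with acoustic determinant $P$, modulo $T\mapsto A^TTA$ with $A\in SL_3(\R)$, are in bijection with the root classes that contain no critical root. The bijection sends $T$ to the class that it represents.
\end{Theorem}

We need three lemmas on the lattices. For a root class $\eta$ put
$$\Omega_\eta=\{p\in\cN:\ |r\cdot p|>k\cdot p\ \text{ for all roots }r\in\eta\}.$$
The hyperplanes $(r\pm k)^\perp$ are locally finite, so $\Omega_\eta$ is open in $\cN$.

\begin{Lemma}
\label{lem:three}
Let $\alpha=(d;m_1,\dots,m_{10})\in I$ have $\alpha^2=-3$, and put $s=\alpha\cdot k$.
\begin{itemize}
\item[(a)] If $s\geq1$, $d\geq1$ and $\alpha$ is not one of the vectors $e_0-2e_i$, then $\alpha\cdot p>0$ for all $p\in\Delta$ with $p_{10}>0$.
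\item[(b)] If $\alpha^\perp$ meets the interior of $\cN$, then $s=\pm1$.
\end{itemize}
\end{Lemma}

\begin{proof}
We have $\sum m_i^2=d^2+3$ and $\sum m_i=3d-s$, and $s$ is odd.

(a) The vector $p$ is a non-negative combination of $e_0$, $(1;1)$, $(2;1,1)$ and $(3;1^j)$, $3\leq j\leq10$, in which $k=(3;1^{10})$ has the coefficient $p_{10}$. It suffices to show that $\alpha$ is non-negative on the other generators. If some $m_i>d$, then $\alpha=e_0-2e_i$. So $m_i\leq d$, which deals with the first three.

Suppose that $m_1+\dots+m_j\geq3d+1$ for some $j\leq9$. Then $m_{j+1}+\dots+m_{10}\leq-2$. If $j=9$, this gives $m_1^2+\dots+m_9^2<d^2$, against the Cauchy-Schwarz inequality. If $j\leq8$, it gives $m_1^2+\dots+m_j^2\leq d^2+1$, hence $(3d+1)^2\leq8(d^2+1)$ and $d=1$. But then $4\leq m_1+\dots+m_j\leq2$, which is absurd.

(b) Suppose otherwise. Applying $W$ and changing the sign, we may assume that $s\geq3$ and that $\alpha\cdot p=0$ for some $p\in\Delta$ with $p_{10}>0$. The vector $\alpha+sk$ has square $s^2-3>0$ and positive product with $p$, so its degree $d+3s$ is positive.

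Assume $d=-d'<0$. From $|\sum m_i|\leq\sum m_i^2$ we get $3d'+s\leq d'^2+3$, so $d'\geq3$. The Cauchy-Schwarz inequality gives $6d's+s^2\leq d'^2+30<3d's+30$, which is impossible for $d',s\geq3$. If $d=0$, then $\alpha$ is a sum of three of the $e_i$ and $\alpha\cdot p>0$. If $d\geq1$, then $\alpha\cdot p>0$ by (a). In all cases we have a contradiction.
\end{proof}

\begin{Lemma}
\label{lem:obstr}
Let $\eta$ be a root class and $(p,q)\in\cN\times H$. If $|r\cdot p|=k\cdot p$ for a root $r\in\eta$, then $\eta$ has an obstruction. If $p\in\Omega_\eta$, then
\begin{itemize}
\item[(a)] $\eta\cdot\ve$ is odd whenever $\ve^2=-1$ and $\ve\cdot p=0$;
\item[(b)] the obstructions for $\eta$ are the vectors $(0,2r)$, where $r\in\eta$ is a root with $r\cdot q=0$.
\end{itemize}
\end{Lemma}

\begin{proof}
For the first statement take $(2r\pm2k,0)$, which has square $-6$.

(a) By (L2) we may assume that $\ve=e_{10}$. The vector $\varphi=k+e_{10}\in E$ is isotropic, with $\varphi\cdot p=k\cdot p$ and $\eta\cdot\varphi\equiv\eta\cdot\ve$. Its orthogonal complement in $E$ is $\Z\varphi\oplus E_8(-1)$, and each class of square $2$ modulo $4$ in $E_8/2E_8$ contains a root. So if $\eta\cdot\varphi$ is even, then $\eta$ contains a root $r$ orthogonal to $\varphi$. It then contains all the roots $r+2j\varphi$, $j\in\Z$. One of them has $|r\cdot p+2j\,k\cdot p|\leq k\cdot p$, a contradiction.

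(b) The obstructions are the vectors $(2\alpha,2\beta)$ with $\alpha\in I$, $\beta\in E$ and
$$\alpha+\beta\equiv\eta\bmod(2I+\Z k),\qquad\alpha\cdot p=\beta\cdot q=0,\qquad-3\leq\alpha^2+\beta^2\leq-1.$$
Those with $\alpha=0$ are the stated ones. We exclude the others.

\textbf{Case 1: $\alpha\neq0$, $\beta\neq0$.} Then $\alpha^2=-1$, $\beta^2=-2$ and $\alpha\equiv\eta+\beta+k$ modulo $2I$. Comparing squares modulo $4$ shows that $\eta\cdot\beta$ is even. Then $\eta\cdot\alpha$ is even, against (a).

\textbf{Case 2: $\beta=0$.} Modulo $2I$ we have either $\alpha\equiv\eta$ and $\alpha^2=-2$, or $\alpha\equiv\eta+k$ and $\alpha^2=-3$. Consider the group generated by the reflections in the vectors of square $-1$ orthogonal to $p$. It fixes $p$, acts trivially modulo $2$, and its translates of $\cN$ cover a neighbourhood of $p$. So we may assume that $\alpha^\perp$ meets the interior of $\cN$.

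If $\alpha^2=-2$, the reflection in $\alpha$ preserves $\cN$ and therefore fixes $k$. Then $\alpha$ is a root in $\eta$ with $\alpha\cdot p=0$. If $\alpha^2=-3$, then $s=\alpha\cdot k=\pm1$ by Lemma~\ref{lem:three}, and $r=\alpha+sk$ is a root in $\eta$ with $|r\cdot p|=k\cdot p$. Both contradict $p\in\Omega_\eta$.
\end{proof}

\begin{Lemma}
\label{lem:chambers}
Let $\eta$ be a root class. The hyperplanes $r^\perp$, for the roots $\pm r\in\eta$, are pairwise disjoint in $H$. The group $W(2)=\{g\in W:g\equiv1\bmod2\}$ is transitive on the chambers into which they divide $H$. The components of $\Omega_\eta$ are convex, and $W(2)$ is transitive on them as well.
\end{Lemma}

\begin{proof}
If $r\equiv r'$ modulo $2E$, then $8$ divides $(r-r')^2$, so $r\cdot r'\equiv2\pmod4$. Unless $r'=\pm r$, the two roots do not span a negative definite plane, and the hyperplanes are disjoint.

Given $r$, write $E=U\oplus E_8(-1)$ with $r$ in the second summand. The isometry equal to $1$ on $U$ and $-1$ on $E_8(-1)$ lies in $W(2)$ and sends $r$ to $-r$. So it exchanges the two chambers adjacent to $r^\perp$, and transitivity follows.

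The orthogonal projection to $E\otimes\R$ maps $\cN$ into $H$. The part of $\Omega_\eta$ lying over a chamber $Q$ is defined in $\cN$ by the inequalities $r\cdot p>k\cdot p$, for the roots $r\in\eta$ that are positive on $Q$. It is convex, and the last statement follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\cT$ be the set of acoustic tensors that are positive definite for all real $y\neq0$ and have a smooth determinant.

\medskip
\textbf{Step 1: $\cT$ is connected and dense among the positive semi-definite tensors.} The positive definite tensors form an open convex set, so it suffices to show that those with a singular determinant have codimension at least two. A singular point is non-real, so it depends on four real parameters. We check that a singularity at a given non-real point imposes six real conditions.

Take the point to be $y=(1,i,0)$ and write
$$T=A(y_1,y_2)+(y_1^2+y_2^2)S+y_3B(y_1,y_2)+y_3^2G,$$
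where the entries of $A$ are harmonic. The complex symmetric matrices $A(1,i)=T(y)$ and $B(1,i)$ and the real symmetric matrix $S$ are independent parameters. The condition that $T(y)$ has rank at most one has real codimension six. If $T(y)$ has rank two, with kernel $x$, the conditions are
$$\det A(1,i)=0,\qquad x^TB(1,i)x=0,\qquad x^T(\partial_1A(1,i)+2S)x=0.$$
If $x$ is not proportional to a real vector, then $S\mapsto x^TSx$ maps onto $\C$, and these are six real conditions. If $x$ is real, the positive definite binary form $x^TT(y_1,y_2,0)x$ would have a double root, which is impossible.

\medskip
\textbf{Step 2: Necessity for smooth $P$.} The roots in $\eta_0$ have even degree $d$ and ten odd entries, so $d^2+2\geq10$ and $|d|\geq4>k\cdot e_0$. Thus $e_0\in\Omega_{\eta_0}$. By Example 1, a tensor $T_1\in\cT$ close to $T_*$ represents $\eta_0$ and has $p\in\Omega_{\eta_0}$, for a suitable marking.

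Join $T_1$ to any $T\in\cT$ by a path in $\cT$ and carry the marking along. The class represented stays $\eta_0$, and by Theorem~\ref{th:complex} it never has an obstruction. By Lemma~\ref{lem:obstr}, $p$ never leaves $\Omega_{\eta_0}$, and $q$ is never orthogonal to a root in $\eta_0$. Allowing for a change of marking, every $T\in\cT$ represents a root class without critical roots.

\medskip
\textbf{Step 3: Sufficiency for smooth $P$.} Let $\Omega'$ be the component of $\Omega_{\eta_0}$ and $Q$ the chamber that contain the periods of $T_1$. Consider the periods of smooth sextics in $\Omega'\times Q$. They are obtained from the interior of this convex set by removing the locally finite family of subspaces $\alpha\cdot p=\beta\cdot q=0$, where $(\alpha,\beta)$ is a root of $L$ with $\alpha,\beta\neq0$. These have codimension two, so the remaining set is connected.

On this set $\eta_0$ has no obstruction, by Lemma~\ref{lem:obstr}. So it is represented by a real $T$, which we scale so that $\det T=P$. Since $P$ is positive, the signature of $T(y)$ does not depend on the real vector $y\neq0$, and it is locally constant in $P$. The period map on $\cM^+$ is open and its fibres are $GL_3(\R)$-orbits. Hence the signature is that of $T_1$ throughout.

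The group $\Gamma$ contains $W(2)\times W(2)$ and the diagonal copy of $W$. By Lemma~\ref{lem:chambers} and (L1), it carries the above situation to any root class without critical roots.

\medskip
\textbf{Step 4: Singular $P$.} Let $T$ be positive semi-definite with $\det T=P$. It represents a class $\eta$, which has no obstruction. Approximate $T$ by tensors in $\cT$. By Step 2, $\eta$ is a root class and $|r\cdot p|\geq k\cdot p$ for all roots $r\in\eta$. By Lemma~\ref{lem:obstr} these inequalities are strict and $r\cdot q\neq0$.

Conversely, let $\eta$ be a root class without critical roots. By Lemmas~\ref{lem:zeros}(b) and \ref{lem:obstr}(a), $(2\eta,0)$ has even product with every algebraic root. So $\eta$ is the class of a line bundle on $C$, by (K4). It has no obstruction, so it is represented by a real $T$ with $\det T=P$. This matrix is a limit of the matrices that represent $\eta$ on nearby smooth positive sextics, and these are positive definite by Step 3. So $T$ is positive semi-definite.

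Finally, by Theorem~\ref{th:complex}, two positive semi-definite tensors with determinant $P$ represent the same class exactly when they differ by an element of $SL_3(\R)$.
\end{proof}

For smooth sextics the criterion reduces to finitely many inequalities.

\begin{Corollary}
\label{cor:ineq}
Let $P$ be a smooth positive sextic, with periods chosen so that $p\in\Delta$. If
\begin{equation}
\label{eq:fib}
p_1+p_2+p_3+p_4\leq p_0\leq2p_1\quad\text{and}\quad p_i\geq p_{i+1}+p_{i+2}\ \ (1\leq i\leq8),
\end{equation}
then $P$ is not an acoustic determinant. If (\ref{eq:fib}) fails and $q$ is orthogonal to no root, then $P$ is an acoustic determinant. There is a non-empty open set of positive sextics that are not acoustic determinants, and another on which the number of inequivalent forms takes its maximal value $496$.
\end{Corollary}

\begin{proof}
Since $P$ is smooth, $p_{10}>0$. Let $r$ be a root of degree at least $4$ that is not a permutation of $(4;3,1^9)$. Lemma~\ref{lem:three}(a), applied to $r-k$, gives $r\cdot p>k\cdot p$. Up to sign and permutation, the remaining roots are the following, and they account for all $496$ classes.
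$$
\begin{array}{ccl}
\text{root}&\text{classes}&\text{the class contains a root with }|r\cdot p|\leq k\cdot p\text{ when}\\ \hline
e_i-e_j&45&|p_i-p_j|\leq k\cdot p\\
(1;1^3)&120&\text{the other seven }p_i\text{ have sum at most }2p_0\\
(2;1^6)&210&\text{the other four }p_i\text{ have sum at most }p_0\\
(3;2,1^7)&120&p_i\geq p_j+p_l,\text{ where }i<j<l\text{ index the even entries}\\
(4;3,1^9)&1&p_0\leq2p_1
\end{array}
$$
All the conditions in the last three rows hold exactly when (\ref{eq:fib}) does. In that case any four of $p_1,\dots,p_{10}$ have sum at most $p_0$, which implies the conditions in the first two rows. The first two statements now follow from Theorem~\ref{th:main}.

The inequalities (\ref{eq:fib}) hold strictly at $p=(1;0.6,10^{-2},10^{-3},\dots,10^{-10})$, which is an interior point of $\Delta$. On the other hand, let $p=p'-\tau k$, where $p'\in H$ is positive on the simple roots of $W$ and $\tau=k\cdot p>0$ is small. Then no root is critical for general $q$. Lemma~\ref{lem:periods} gives the two open sets.
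\end{proof}

\section{Extremal quadratic forms and extremal polynomials}
\label{sec:extremals}

Call two forms equivalent if one is obtained from the other by a substitution $\xi\mapsto A\xi B^T$ with $A,B\in GL_3(\R)$. The next theorem is the classification of the extremals. By \cite{BRSS}, it also describes all extreme rays of the cone of quasiconvex forms other than the squares.

\begin{Theorem}
\label{th:class}
The acoustic determinant of an extremal is tame, and its periods can be chosen as $((1;t),q)$ with
\begin{equation}
\label{eq:param}
0\leq t<\tfrac12,\qquad q\in H,\qquad r\cdot q\neq0\ \text{ for all roots }r\in\eta_0.
\end{equation}
Every pair $(t,q)$ satisfying (\ref{eq:param}) comes from exactly one equivalence class of extremals. Two pairs $(t,q)$ and $(t',q')$ give the same class if and only if $t'=t$ and $q'$ is a positive multiple of $gq$, where $g\in W$ is congruent modulo $2$ to a permutation of $e_1,\dots,e_{10}$ that fixes $e_1$ when $t>0$. The determinant is an extremal polynomial if and only if $t=0$.
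\end{Theorem}

We first locate the periods, and then relate extremality to the number $\delta$.

\begin{Lemma}
\label{lem:edge}
Let $P$ be tame with $\delta(P)\geq9$ and $p\in\Delta$, and let $\eta$ be a root class. Then $p\in\Omega_\eta$ if and only if $\eta=\eta_0$ and $p$ is proportional to $(1;t)$ with $t<1/2$.
\end{Lemma}

\begin{proof}
Let $p\in\Omega_\eta$. We use Lemmas~\ref{lem:zeros}(c) and \ref{lem:obstr}(a). The point $(1+t;1,t)$ is orthogonal to the nine vectors $e_0-e_1-e_2,e_3,\dots,e_{10}$, whose sum is congruent to $k$ modulo $2$. This would make $\eta\cdot k$ odd, which is impossible. So we may take $p=(1;t)$, and $\eta\cdot e_i$ is odd for $i\geq2$. The only classes in $E/2E$ with this property are $\eta_0$ and that of the isotropic vector $(3;0,1^9)$. Thus $\eta=\eta_0$.

The root $r=(4;3,1^9)$ has $r\cdot p>0$ and $r\cdot p-k\cdot p=1-2t$, so $t<1/2$ is necessary. Conversely, for any root $r\in\eta_0$ of positive degree, $r-k=(d;m_1,\dots,m_{10})$ has $d\geq1$ and $m_1^2\leq d^2+3\leq4d^2$. Hence $(r-k)\cdot p\geq d(1-2t)$, which is positive for $t<1/2$.
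\end{proof}

The following auxiliary lemma is close in spirit to the analysis of zeros in \cite{BRSS}. We give a full proof.

\begin{Lemma}
\label{lem:nine}
A quasiconvex form $f$ is extremal if and only if its determinant $P$ is tame and $\delta(P)\geq9$.
\end{Lemma}

\begin{proof}
\textbf{Step 1: The real zeros of the determinant of an extremal are isolated double points.} An extremal is not polyconvex. Quarez \cite[Theorem 4.4]{Qua} proved that a non-negative biquadratic form with infinitely many zeros in $\R\mathbb P^2\times\R\mathbb P^2$ is a sum of squares. So $P$ has finitely many real zeros, and at each zero of $f(x\otimes y)$ both the $y$-matrix $T$ and the analogous $x$-matrix have rank two.

Suppose that $P$ vanishes to order greater than two. Put the corresponding zero of $f$ at $x=y=(0,0,1)$, and write $x=(x',x_3)$, $y=(y',y_3)$. The Hessian in $(x',y')$ has positive definite diagonal blocks, and its Schur complement vanishes. After linear changes the quadratic part is therefore $|x'-y'|^2$. With $m=y_3x'-x_3y'$ we get
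$$f(x\otimes y)=|m|^2+y_3A(x',y')+x_3B(x',y')+G(x',y'),$$
where $A,B,G$ have bidegrees $(2,1),(1,2),(2,2)$. Non-negativity of $f(y\otimes y)$ forces $A(y',y')+B(y',y')=0$.

The expressions $y_3A+x_3B$ with this property form a space of dimension $12-4=8$. This space contains the eight-dimensional space of expressions $2m\cdot l(x',y')$, with $l$ a pair of bilinear forms, so the two coincide. Hence $f=|m+l|^2+G'(x',y')$. When $x'$ and $y'$ are independent, $m$ takes every value as $x_3,y_3$ vary. So $G'\geq0$, and $G'$ is a sum of squares by \cite{Ter}. Thus $f$ is polyconvex, a contradiction.

\medskip
\textbf{Step 2: The squares that can be subtracted.} Assume that the real zeros of $P$ are isolated double points. A positive multiple of $(x\cdot l(y))^2$ can be subtracted from $f$ exactly when $l^TT^{-1}l$ is bounded on the set $P>0$. Near a zero $u^2+z^{2n}$ there is an invertible real analytic matrix $A$ with $A^TTA=\mathrm{diag}(1,1,P)$. The condition there is that the third component of $A^Tl$ lies in the ideal $(u,z^n)$. These are $\delta(P)$ linear conditions on the nine-dimensional space of vectors $l$. So an extremal has $\delta(P)\geq9$.

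\medskip
\textbf{Step 3: The second alternative of Lemma~\ref{lem:irred} does not occur for an acoustic determinant.} Let $T'\in\cT$, with determinant curve $C'$. Conjugation acts freely on $C'$, with quotient a closed surface $\Sigma$. For $y\in C'$ the conic $x^TT'(y)x=0$ is a pair of lines. These lines form a double cover of $C'$, obtained by taking the square root of a principal minor, so its class is the non-zero class represented by $T'$. Conjugation acts on this cover, and the quotient is a double cover of $\Sigma$. Let $\rho\in H^1(\Sigma,\Z/2)$ be the sum of its class and the class of $C'\to\Sigma$. Then $\rho\neq0$. The number $\rho^2\in\Z/2$ does not depend on $T'$, because $\cT$ is connected.

Take $T'$ close to a positive semi-definite $T$ whose determinant has isolated double points as its real zeros. Near such a zero, the cover by lines is trivial and conjugation exchanges its sheets. So $\rho$ vanishes on the corresponding piece of $\Sigma$, which has one boundary circle. Collapsing each piece to a point gives a closed surface $\Sigma'$. The class $\rho$ comes from $\Sigma'$, and its square can be computed there.

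For $T=T_*$, the surface $\Sigma'$ is the quotient of a sphere by a free involution, hence a projective plane, and $\rho^2=1$. If $P=g\bar g$ as in Lemma~\ref{lem:irred}, the complement of the pieces in $C'$ consists of two conjugate halves. Then $\Sigma'$ is orientable and $\rho^2=0$, a contradiction. Together with Steps 1 and 2, this proves the necessity.

\medskip
\textbf{Step 4: Sufficiency.} Let $P$ be tame with $\delta(P)\geq9$. It is irreducible by Step 3. By Theorem~\ref{th:main} and Lemma~\ref{lem:edge}, we may assume that $p=(1;t)$ and that $T$ represents $\eta_0$. By (\ref{eq:res}), the vectors $l$ are identified with the sections of $F(1)=\eta_0\otimes\omega_C$. The ideal $(u,z^n)$ is the conductor of the singularity. So the vectors that satisfy the conditions of Step 2 give sections of $\omega_{\tilde C}\otimes\nu^*\eta_0$, where $\nu\colon\tilde C\to C$ is the normalization.

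If $\delta(P)=10$, this bundle has negative degree. If $\delta(P)=9$, then $\tilde C$ has genus one, and it suffices to show that $\nu^*\eta_0$ is non-trivial. By Lemma~\ref{lem:zeros}(a), the bundles of order two that are trivial on $\tilde C$ have classes in the span of $(2e_i,0)$, $2\leq i\leq10$. But $e_1+\dots+e_{10}$ is not in the span of $e_2,\dots,e_{10}$ and $k$ modulo $2$. So $l=0$ in both cases, and $f$ is extremal.
\end{proof}

\begin{Lemma}
\label{lem:ten}
A non-negative sextic $P$ is extremal and not a square if and only if it is tame and $\delta(P)=10$.
\end{Lemma}

\begin{proof}
This is essentially contained in \cite{KS,BRSS}. An extremal sextic that is not a square is not a sum of squares. A non-negative sextic is a sum of squares if it has infinitely many real zeros, or if it is at most quadratic in one variable \cite{CLR}. So the real zeros of $P$ are isolated double points. If $\delta(P)\leq9$, some non-zero real cubic lies in all the ideals $(u,z^n)$. A positive multiple of its square can be subtracted from $P$, a contradiction. So $\delta(P)=10$, and $P$ is tame by Lemma~\ref{lem:irred}.

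Conversely, let $P$ be tame with $\delta(P)=10$, and let $0\leq P'\leq P$. At a zero $u^2+z^{2n}$, the sextic $P'$ vanishes to order at least $2n$ on each branch. So it meets the irreducible curve $C$ with total multiplicity at least $40>36$, and it is a multiple of $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:class}]
By Lemma~\ref{lem:nine}, the extremals are the quasiconvex forms with a tame determinant and $\delta\geq9$. By Theorem~\ref{th:main} and Lemma~\ref{lem:edge}, such a sextic is an acoustic determinant exactly when its periods can be chosen to satisfy (\ref{eq:param}). The form is then unique up to a linear change of $x$. Hence two extremals are equivalent exactly when their determinants are equivalent under $GL_3(\R)$.

By Lemma~\ref{lem:periods}, each pair $(t,q)$ is attained by a non-negative simple sextic. It has $\delta\geq9$ by Lemma~\ref{lem:zeros}, and we claim that it is tame. Otherwise, by Lemma~\ref{lem:irred}, it equals $g\bar g$ with $\delta=9$ and all intersection points real. Then the curve $g=0$ is connected, so regluing by $-1$ at all the real zeros gives the trivial bundle. By Lemma~\ref{lem:zeros}(a) this means that $e_2+\dots+e_{10}\in2I+\Z k$, which is false.

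Two pairs give equivalent sextics exactly when they are related by $\Gamma$. The set $\Delta$ is a fundamental domain for $W$, and the stabilizer of $(1;t)$ is the stated group of permutations. This gives the identifications in the theorem. The last statement follows from Lemmas~\ref{lem:zeros}(c) and \ref{lem:ten}.
\end{proof}

In particular, by Lemma~\ref{lem:chambers}, the equivalence classes of extremals form a connected space of dimension ten. Those with an extremal determinant form its nine-dimensional boundary part $t=0$. For these the condition on $q$ has a simple algebraic meaning, which gives the exact converse of the theorems in \cite{HM1,HM2,HH}.

\begin{Theorem}
\label{th:poly}
Let $P$ be an extremal sextic that is not a square. Then $P$ is an acoustic determinant if and only if it cannot be written as $b^2+ac$, with real forms $a,b,c$ of degrees $2,3,4$ and $a$ positive definite. The quasiconvex form is then extremal and is unique up to a linear change of $x$.
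\end{Theorem}

\begin{proof}
By Lemma~\ref{lem:ten}, $P$ is tame and we may take $p=e_0$. By Theorem~\ref{th:main} and Lemma~\ref{lem:edge}, $P$ is an acoustic determinant exactly when no root of $\eta_0$ is orthogonal to $q$. The form then represents $\eta_0$, is unique, and is extremal by Lemma~\ref{lem:nine}.

Whenever $P=b^2+ac$ and $a$ does not vanish at the singular points of $C$, the cokernel of $\left(\begin{smallmatrix}a&b\\ b&-c\end{smallmatrix}\right)$ is a line bundle $\eta(2)$. Here $\eta^2\cong\cO_C$, and $\eta(1)$ has a section $s$ with $s^2=a$.

\medskip
\textbf{Case 1: $P=b^2+ac$ with $a$ positive definite.} The bundle $\eta$ is non-trivial, since $a$ is not the square of a linear form. By Lemma~\ref{lem:sign} it is $\eta_0$. Thus $H^0(\eta_0(1))\neq0$, so $\eta_0$ is not represented and $P$ is not an acoustic determinant.

\medskip
\textbf{Case 2: A root $r\in\eta_0$ is orthogonal to $q$.} We must find $a,b,c$. By Lemmas~\ref{lem:obstr} and \ref{lem:chambers}, the only obstructions for $\eta_0$ are $\pm v$, where $v=(0,2r)$. The class $D=h+v$ has $D^2=-2$ and $D\cdot h=2$, so it is effective.

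Let $\lambda$ be an exceptional curve. Then $v\cdot\lambda$ is even by (K4), and $|v\cdot\lambda|\leq\sqrt8$. If $v\cdot\lambda=\pm2$, then $v\pm2\lambda$ is a further obstruction. So $D$ is orthogonal to all exceptional curves.

Since $D^2<0$, some component $\lambda$ of $D$ has $D\cdot\lambda<0$. Then $\lambda^2=-2$, and $\lambda\cdot h$ is $1$ or $2$. Suppose that $\lambda\cdot h=1$. The algebraic vector $v'=2\lambda-h\in L$ has square $-10$ and vanishes in $V$. The product $v\cdot v'=2D\cdot\lambda-2$ is at most $-4$ and at least $-\sqrt{40}$. So $v'-v$ is an obstruction of square $-6$ or $-2$, a contradiction. Hence $\lambda\cdot h=2$, and $D-\lambda$ is a sum of exceptional curves. It is orthogonal to $D$, so $(D-\lambda)^2=\lambda^2-D^2=0$ and $D=\lambda$.

Thus $D$ is a smooth rational curve that misses the exceptional curves. The involution $w\mapsto-w$ sends it to $h-v\neq D$, while conjugation preserves it. So $D$ maps isomorphically onto a smooth real conic $a=0$ that misses the singular points of $C$, and $w=b$ on $D$ for a real cubic $b$. This gives $P=b^2+ac$.

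It remains to show that $a$ is definite. Deforming $a,b,c$ to general forms, and applying Step 3 of the proof of Theorem~\ref{th:complex}, we see that the bundle $\eta$ above has the class of $v$. So it is $\eta_0$, and $s$ takes opposite non-zero values on the two branches at each singular point. Replacing $(a,c)$ by $(-a,-c)$ if necessary, we may assume that $s$ is a real section of $\cO(1)$ on the normalization.

The map $(y,s)$ embeds the normalization in the smooth real quadric $s^2=a(y)$, as a real rational curve of degree six without real points. Such a curve has bidegree $(1,5)$, so conjugation preserves both rulings. If the quadric had a real point, the two lines through it would be real, and one of them would meet the curve in a single, necessarily real, point. So the quadric has no real points, and $-a$ is positive definite. The identity $P=b^2+(-a)(-c)$ completes the proof.
\end{proof}

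\textbf{Example 2.} The Robinson polynomial
$$\sum_iy_i^6-\sum_{i\neq j}y_i^4y_j^2+3y_1^2y_2^2y_3^2$$
is extremal, and it is congruent to $(3y_1y_2y_3)^2$ modulo $y_1^2+y_2^2+y_3^2$. So it is not an acoustic determinant, as was shown in \cite{BK} by examining all $1024$ line bundles of order at most two.\\

\textbf{Example 3.} The Motzkin polynomial $y_1^4y_2^2+y_1^2y_2^4+y_3^6-3y_1^2y_2^2y_3^2$ is extremal \cite{CL}, and it is congruent to $y_3^2(y_1^2-y_2^2)^2$ modulo $y_1^2+y_2^2+y_3^2$. So it is not an acoustic determinant either. By Theorem~\ref{th:class}, such examples lie on hypersurfaces in the nine-dimensional space of extremal sextics. Every other non-square extremal sextic is the determinant of an essentially unique extremal form.

\begin{thebibliography}{99}
\bibitem{Bea} A. Beauville. Determinantal hypersurfaces. \emph{Michigan Math. J.} 48 (2000), 39--64.
\bibitem{BHORS} G. Blekherman, J. Hauenstein, J. C. Ottem, K. Ranestad and B. Sturmfels. Algebraic boundaries of Hilbert's SOS cones. \emph{Compos. Math.} 148 (2012), 1717--1735.
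\bibitem{BRSS} G. Blekherman, B. Rai\c t\u a, I. Shankar and R. Sinn. Weak and strong extremal biquadratics. arXiv:2204.10625.
\bibitem{BK} C. Br\"user and M. Kummer. (Positive) quadratic determinantal representations of quartic curves and the Robinson polynomial. \emph{Linear Algebra Appl.} 728 (2026), 232--262.
\bibitem{BS} A. Buckley and K. \v Sivic. New examples of extremal positive linear maps. \emph{Linear Algebra Appl.} 598 (2020).
\bibitem{CL} M. D. Choi and T. Y. Lam. Extremal positive semidefinite forms. \emph{Math. Ann.} 231 (1977), 1--18.
\bibitem{CLR} M. D. Choi, T. Y. Lam and B. Reznick. Real zeros of positive semidefinite forms I. \emph{Math. Z.} 171 (1980), 1--26.
\bibitem{Cob} A. B. Coble. The ten nodes of the rational sextic and of the Cayley symmetroid. \emph{Amer. J. Math.} 41 (1919), 243--265.
\bibitem{CD} F. Cossec and I. Dolgachev. \emph{Enriques Surfaces I}. Birkh\"auser, 1989.
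\bibitem{Dac} B. Dacorogna. \emph{Direct Methods in the Calculus of Variations}, 2nd ed. Springer, 2008.
\bibitem{Deg} A. Degtyarev. On deformations of singular plane sextics. \emph{J. Algebraic Geom.} 17 (2008), 101--135.
\bibitem{DI} A. Degtyarev and I. Itenberg. Real plane sextics without real points. arXiv:2403.01252.
\bibitem{vG} B. van Geemen. Some remarks on Brauer groups of K3 surfaces. \emph{Adv. Math.} 197 (2005), 222--247.
\bibitem{GHS} V. Gritsenko, K. Hulek and G. K. Sankaran. Abelianisation of orthogonal groups and the fundamental group of modular varieties. \emph{J. Algebra} 322 (2009), 463--478.
\bibitem{HA} D. Harutyunyan and G. Amirkhanyan. Rank-one convexity, polyconvexity, and extremality for three-dimensional elasticity tensors in various symmetry classes. arXiv:2607.21828.
\bibitem{HH} D. Harutyunyan and N. Hovsepyan. On the extreme rays of the cone of $3\times3$ quasiconvex quadratic forms: extremal determinants vs extremal and polyconvex forms. \emph{Arch. Ration. Mech. Anal.} 244 (2022).
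\bibitem{HM1} D. Harutyunyan and G. W. Milton. On the relation between extremal elasticity tensors with orthotropic symmetry and extremal polynomials. arXiv:1411.4216.
\bibitem{HM2} D. Harutyunyan and G. W. Milton. Towards characterization of all $3\times3$ extremal quasiconvex quadratic forms. \emph{Comm. Pure Appl. Math.} 70 (2017), 2164--2190.
\bibitem{KS} A. Kunert and C. Scheiderer. Extreme positive ternary sextics. \emph{Trans. Amer. Math. Soc.} 370 (2018), 3997--4013.
\bibitem{Mil} G. W. Milton. On characterizing the set of possible effective tensors of composites: the variational method and the translation method. \emph{Comm. Pure Appl. Math.} 43 (1990), 63--125.
\bibitem{Nik} V. V. Nikulin. Integral symmetric bilinear forms and some of their applications. \emph{Math. USSR Izv.} 14 (1980), 103--167.
\bibitem{Qua} R. Quarez. On the real zeros of positive semidefinite biquadratic forms. \emph{Comm. Algebra} 43 (2015), 1317--1353.
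\bibitem{Sha} J. Shah. A complete moduli space for K3 surfaces of degree 2. \emph{Ann. of Math.} 112 (1980), 485--510.
\bibitem{Ter} F. J. Terpstra. Die Darstellung biquadratischer Formen als Summen von Quadraten mit Anwendung auf die Variationsrechnung. \emph{Math. Ann.} 116 (1939), 166--180.
\bibitem{Vin} \`E. B. Vinberg. On groups of unit elements of certain quadratic forms. \emph{Math. USSR Sb.} 16 (1972), 17--35.
\end{thebibliography}

\end{document}
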